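\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\calo}{{\cal O}}
\newcommand{\6}{\partial}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Pic}{\operatorname{Pic}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

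\begin{center}
{\LARGE\bf Exotic Hopf manifolds\\[3mm] and their holomorphic bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\hspace{0.1\linewidth}
\begin{minipage}[t]{0.75\linewidth}
{\bf Abstract}\\
Kodaira proved that every complex structure on $S^1\times S^3$ is a Hopf
surface. We show that the corresponding statement for $S^1\times S^5$ is
false, even if one allows all submanifolds of Hopf manifolds and their
deformations. The new threefolds have no locally conformally K\"ahler metric
and no global strongly pseudoconvex hypersurface. They carry irreducible
holomorphic bundles of every large rank, whereas all bundles on a Hopf
threefold are filtrable. The same construction gives fourfolds homeomorphic
to $S^1\times S^7$, and examples in every dimension $n\geq 3$ with the
fundamental group and the Betti numbers of a Hopf manifold.
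\end{minipage}
}

{\small \tableofcontents}

\section{Introduction}

A {\bf linear Hopf manifold} is a quotient
$(\C^n\backslash 0)/\langle g\rangle$, where $g$ is a linear contraction,
that is, an invertible matrix with all eigenvalues in the open unit disc.
It is diffeomorphic to $S^1\times S^{2n-1}$. We say that a compact complex
manifold is {\bf of Hopf type} if it embeds holomorphically into a linear
Hopf manifold. In dimension $\geq 3$, these are precisely the locally
conformally K\"ahler (LCK) manifolds with potential (\cite{OV1}).
The class contains the Vaisman manifolds and the non-linear Hopf manifolds.
More generally, it contains the smooth quotients of punctured Stein
varieties by contractions (\cite{OV2}).

In dimension 2, the geometry of a Hopf manifold is forced by its topology.
Kodaira proved that a surface homeomorphic to $S^1\times S^3$ is a Hopf
surface, and that it is enough to assume $\pi_1=\Z$ and $b_2=0$
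(\cite{Ko2}, \cite{Ko3}). It is an old problem to find what remains of
this in higher dimension. Brieskorn and Van de Ven (\cite{BV}) obtained new
complex structures on products of a circle and a homotopy sphere from
weighted homogeneous singularities. These are again of Hopf type. Kato
(\cite{Ka1}) studied $S^1\times S^5$. He showed that a threefold with
$b_1=1$ and $b_2=0$ is covered by a punctured affine variety, provided that
it has an equidimensional elliptic fibration over a projective surface.
As far as we know, every complex structure on $S^1\times S^5$ in the
literature is of Hopf type.

Holomorphic bundles give a test for this property. A coherent sheaf is
{\bf filtrable} if it has a finite filtration by coherent subsheaves with
subquotients of rank $\leq 1$. A bundle of rank $r$ is {\bf irreducible}
if it has no coherent subsheaves of rank $k$ with $0<k<r$. Verbitsky
(\cite{V}) proved that all bundles on a diagonal Hopf manifold of dimension
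$\geq 3$ are filtrable. Ornea and Verbitsky (\cite{OV2}) have recently
extended this to all manifolds of Hopf type of dimension $\geq 3$.

We show that the topology implies neither the Hopf type nor filtrability.
Two manifolds are called {\bf deformations} of each other if they are fibres
of one proper holomorphic submersion over a connected complex manifold.

\begin{theorem}\label{main}
For every $n\geq 3$ there is a compact complex $n$-fold $M$ diffeomorphic
to $S^1\times N$, where $N$ is a simply connected $\Z/2$-homology sphere,
with the following properties.
\begin{description}
\item[(i)] For $n=3$, $M$ is diffeomorphic to $S^1\times S^5$.
For $n=4$, it is homeomorphic to $S^1\times S^7$.
\item[(ii)] Neither $M$ nor any deformation of $M$ is of Hopf type.
\item[(iii)] $M$ has no LCK metric and no global strongly pseudoconvex
hypersurface. In particular, it has no global spherical shell.
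\item[(iv)] $M$ carries an irreducible holomorphic bundle of every
sufficiently large rank.
\item[(v)] $M$ contains exactly one irreducible complex hypersurface, has
algebraic dimension 0, and admits a holomorphic flow of positive
topological entropy.
\end{description}
\end{theorem}

\noindent{\bf Proof:} For the topology of $M$, see Corollary \ref{tori}.
Part (ii) is Theorem \ref{large}, part (iii) is Propositions \ref{lck} and
\ref{gsph}, part (iv) is Theorem \ref{irred}, and part (v) is
Proposition \ref{divisors} and Remark \ref{entropy}. \qed

\medskip

Filtrability can fail even for the tangent bundle.

\begin{theorem}\label{mainK3}
There is a complex structure on $S^1\times S^5$ which satisfies (ii) and
(iii) of Theorem \ref{main}, and whose tangent bundle is not filtrable.
\end{theorem}

\noindent{\bf Proof:} See Subsection \ref{tangent}. \qed

\medskip

Here is an outline of the construction. We take an automorphism $f$ of a
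compact manifold $Y$ with a linearizable fixed point, and suspend it over an
elliptic curve. The fixed point sweeps out an elliptic curve in the
suspension. We remove this curve and glue in a diagonal Hopf manifold $H$ of
codimension one (Section \ref{surgery}). The result is $S^1\times N$, where
$N$ is an open book with monodromy $f$. For suitable automorphisms of tori
and K3 surfaces, $N$ is a sphere (Section \ref{spheres}).

The universal cover of a manifold of Hopf type with $\pi_1=\Z$ has a
distinguished end, the vertex of the cone. In our examples, $M$ and $H$
distinguish opposite ends. This is the source of (ii) and (iii)
(Section \ref{comparison}). The irreducible bundles come from the periodic
orbits of $f$ on the dual torus (Section \ref{bundles}).

The ingredients have separate histories. Exchanging an elliptic curve for a
Hopf surface goes back to Tsuji's work on $S^3\times S^3$ (\cite{Ts}), and a
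toric form of this surgery appears in \cite{BM}. For suspensions, see
\cite{Man}. The smooth manifolds $N$ obtained from tori are those of Cappell
and Shaneson (\cite{CS}), and the K3 automorphisms are McMullen's
(\cite{McM}). What is new is the observation that the Cappell--Shaneson
surgery becomes holomorphic after multiplication by a circle, and the
geometry of the manifolds it produces.

\begin{remark}
For $n\geq 5$, we do not know whether $N$ can be taken to be a sphere.
Our torus construction would require a Cappell--Shaneson polynomial of
degree $2n-2$ without real roots (see \cite{EIP} for the existence problem).
We do not determine the smooth type of $N$ for $n=4$. Part (ii) concerns a
single family, and makes no claim about chains of families.
\end{remark}

\section{Holomorphic surgery on a suspension}\label{surgery}

\subsection{The suspension of an automorphism}

Let $Y$ be a compact connected complex manifold of dimension $m\geq 2$,
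and $f$ an automorphism of $Y$ fixing a point $o$. We assume that in some
coordinates centred at $o$,
\[ f(z_1,\dots,z_m)=(\alpha_1z_1,\dots,\alpha_mz_m). \]
Choose $\mu_j\in\C$ with
\[ e^{2\pi i\mu_j}=\alpha_j,\qquad \Re\mu_j>1. \]
For $s\in\C$ and $w\in\C^m$, we write
$e^{\mu s}w=(e^{\mu_1s}w_1,\dots,e^{\mu_ms}w_m)$.

Consider the following commuting automorphisms of $\C\times Y$:
\[ \sigma(u,y)=(u+2\pi i,f(y)),\qquad \Phi_s(u,y)=(u-s,y),
   \qquad \gamma=\Phi_1. \]
Put $\tilde S=(\C\times Y)/\langle\sigma\rangle$ and
$S=\tilde S/\langle\gamma\rangle$. The function $t=e^u$ makes $\tilde S$ a
fibre bundle over $\C^*$ with fibre $Y$. The image of $\C\times\{o\}$ is a
section $\tilde C\subset\tilde S$, covering an elliptic curve $C\subset S$.

Define a continuous function $\rho\geq 0$ on $\C\times\C^m$ by
\[ \rho(t,w)^2=\sum_j|t|^{2\Re\mu_j}|w_j|^2 . \]

\begin{claim}\label{chart}
For small $\epsilon>0$, the formulas $t=e^u$, $z=e^{\mu u}w$ identify
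\[ U=\{(t,w)\in\C^*\times\C^m \ |\ \rho<\epsilon\} \]
with a neighbourhood of $\tilde C$ in $\tilde S$. For real $s$, the map
$\Phi_s$ preserves $U$ and $\rho$, and is given by
\begin{equation}\label{flow}
\Phi_s(t,w)=(e^{-s}t,e^{\mu s}w).
\end{equation}
\end{claim}

\noindent{\bf Proof:} Given $(t,w)$, choose $u$ with $e^u=t$ and
$|\Im u|<2\pi$. Then $|z|\leq {\rm const}\cdot\rho$, so $z$ lies in the
linearizing chart when $\epsilon$ is small. Replacing $u$ by $u+2\pi i$
replaces $z$ by $f(z)$. Hence the point of $\tilde S$ does not depend on
the choice. The resulting holomorphic map commutes with the projections to
$\C^*$ and is injective on each fibre, so it is an open embedding. The last
assertion follows by substitution. \qed

\subsection{Replacing an elliptic curve by a Hopf manifold}

Let
\[ W=\{(t,w)\in\C\times(\C^m\backslash 0)\ |\ \rho<\epsilon\},\qquad
   \tilde H=\{0\}\times(\C^m\backslash 0)\subset W. \]
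The sets $U\backslash\tilde C$ and $W\backslash\tilde H$ coincide: both are
$\{0<\rho<\epsilon\}$. Glue along this set to obtain
\[ \tilde M=(\tilde S\backslash\tilde C)\cup W. \]
For $\delta<\epsilon$, the subset $\{\rho\leq\delta\}$ of $U$ is proper over
$\C^*$, hence closed in $\tilde S$. So $\rho$, extended by the constant
$\epsilon$, is continuous on $\tilde M$. Two points with the same value of
$\rho$ lie in one of the two open pieces. Therefore $\tilde M$ is Hausdorff,
and it is a complex manifold of dimension $n=m+1$.

The function $t$ is holomorphic on $\tilde M$, with zero divisor $\tilde H$.
Its other fibres are copies of $Y\backslash o$, which we call the
{\bf pages}. Formula \eqref{flow} holds near $\{\rho=0\}$ for complex $s$
as well. It extends $\Phi_s$ to a holomorphic action of $\C$ on $\tilde M$.

\begin{proposition}\label{product}
There is a diffeomorphism $\tilde M\cong\R\times N$ under which $\Phi_s$,
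$s\in\R$, is the translation by $s$. The manifold $N$ is closed, and is
obtained from the mapping torus $N_0$ of $f$ by surgery on the circle $c$
swept out by $o$.
\end{proposition}

\noindent{\bf Proof:} On $\tilde M\backslash\tilde H$, put
$\ell_1=-\log|t|$. On $W$, let $\ell_2$ be the unique real $s$ with
$|e^{-\mu s}w|=1$. It exists and is smooth because $\Re\mu_j>0$. Both
functions satisfy $\ell_j\circ\Phi_s=\ell_j+s$. Choose a cut-off function
$\chi(\rho)$, equal to 1 near $\rho=0$ and to 0 near $\rho=\epsilon$. Then
\[ \ell=(1-\chi)\ell_1+\chi\ell_2 \]
is smooth on $\tilde M$, and $\ell\circ\Phi_s=\ell+s$. This gives the product
decomposition, with $N=\ell^{-1}(0)=\tilde M/\R$.

We have $\tilde S/\R=N_0$. The part $\{\rho\leq\epsilon/2\}$ of $U/\R$ is
\[ \{|t|=1,\ |w|\leq\epsilon/2\}=S^1\times D^{2m}, \]
a tubular neighbourhood of $c$. In $N$ it is replaced by the corresponding
part of $W/\R$, which is
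\[ N''=\{(t,w)\ |\ |w|=1,\ \rho\leq\epsilon/2\}. \]
For fixed $w\neq 0$, $\rho$ increases strictly from 0 to $\infty$ with $|t|$.
So $N''\cong D^2\times S^{2m-1}$. The gluing along the boundary commutes
with the rotations of $t$, hence this is a surgery on $c$. \qed

\begin{definition}\label{book}
The compact complex manifold $M=\tilde M/\langle\gamma\rangle\cong S^1\times N$
is called the {\bf holomorphic open book} of $(Y,f,o)$. The hypersurface
$H=\tilde H/\langle\gamma\rangle$ is called its {\bf binding}.
\end{definition}

The binding is a diagonal Hopf manifold. We shall often use the relations
\begin{equation}\label{opposite}
t\circ\gamma=e^{-1}t \ \text{ on }\tilde M,\qquad
w_j\circ\gamma=e^{\mu_j}w_j \ \text{ on }\tilde H.
\end{equation}
Thus $\gamma$ contracts $t$ and expands $w$.

\subsection{Topology of the open book}

\begin{proposition}\label{topology}
\ \begin{description}
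\item[(i)] $\pi_1(N)$ is the quotient of $\pi_1(Y,o)$ by the relations
$f_*g=g$.
\item[(ii)] Let $R=\Z$ or $\Z/2$. If $f_*-1$ is invertible on $H_k(Y,R)$ for
all $0<k<2m$, then $N$ is an $R$-homology sphere.
\end{description}
\end{proposition}

\noindent{\bf Proof:} We have $\pi_1(N_0)=\pi_1(Y,o)\rtimes\Z$, with $\Z$
generated by $c$. Since $\dim N_0\geq 5$, the surgery divides this group by
the normal closure of $c$. This gives (i).

The Wang sequence of the pair $(N_0,c)$, with coefficients in $R$, is
\[ H_k(Y,o)\xrightarrow{f_*-1}H_k(Y,o)\to H_k(N_0,c)\to
   H_{k-1}(Y,o)\xrightarrow{f_*-1}H_{k-1}(Y,o). \]
It shows that $H_k(N_0,c)=0$ for $k<2m$. By excision, $H_k(N,N'')=0$ in the
same range. As $N''$ is homotopy equivalent to $S^{2m-1}$, we get $H_k(N)=0$
for $1\leq k\leq 2m-2$. This includes all $1\leq k\leq m$. Poincar\'e duality
on the orientable $(2m+1)$-manifold $N$ finishes the proof. \qed

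\section{Open books which are spheres}\label{spheres}

\subsection{Complex tori}

Let $P\in\Z[x]$ be monic of degree $2m$, with $P(0)=1$, and let
$A\in SL(2m,\Z)$ be its companion matrix. Put
\[ d_k=\det(\Lambda^kA-1),\qquad 0<k<2m. \]
A prime $p$ divides $d_k$ if and only if some $k$ roots of $P$ in
$\overline\F_p$, counted with multiplicity, have product 1. Equivalently,
$P$ has a monic factor of degree $k$ over $\overline\F_p$ with constant term
$(-1)^k$. The remaining roots then have product 1 too, so it suffices to test
$k\leq m$. Note that $d_1=P(1)$.

Polynomials with all $d_k=\pm1$ are called {\bf Cappell--Shaneson
polynomials}. They were found in degree 4 in \cite{CS} and in degree 6 in
\cite{GJ}; see also \cite{EIP}. We need examples without real roots. No
novelty is claimed for the two explicit polynomials below.

\begin{lemma}\label{poly}
For every $m\geq 2$ there is a monic $P\in\Z[x]$ of degree $2m$ without real
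roots, such that $P(0)=P(1)=1$ and all $d_k$ are odd. For $m=2$ and $m=3$,
one can choose $P$ with all $d_k=\pm1$.
\end{lemma}

\noindent{\bf Proof:} For $m=2$, take $P=x^4-x+1$, which is positive on $\R$.
In a product $(x^2+ax+1)(x^2+bx+1)$, the coefficients of $x^3$ and $x$ are
equal. In $P$ they differ by 1. So no prime divides $d_2$.

For $m=3$, take
\[ P=x^6+x^5-x^4-2x^3+x+1. \]
It is positive on $\R$, because
$4P=(2x^3+x^2-2x-1)^2+3x^4-2x^2+3$.
Suppose that $P=(x^2+ax+1)(x^4+bx^3+cx^2+dx+1)$ over some field.
The coefficients of $x^5$ and $x$ give $b=d$. Then the coefficients of $x^4$
and $x^2$ are equal, which gives $-1=0$. Suppose next that
$P=(x^3+ax^2+bx-1)(x^3+cx^2+dx-1)$. Comparing coefficients, we find
\[ a+c=1,\quad b+d=-1,\quad ac=0,\quad bd=1,\quad ad+bc=0. \]
By symmetry we may assume $a=0$ and $c=1$. Then $b=0$, contradicting $bd=1$.
So no prime divides $d_2$ or $d_3$.

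For $m\geq 4$, let $Q\in\F_2[x]$ be the minimal polynomial of a generator
$\xi$ of $\F_{2^{2m}}^*$. Its roots are $\xi^{2^j}$, $0\leq j<2m$. The product
of a proper non-empty set of roots is $\xi^a$ with $0<a<2^{2m}-1$, hence is
not 1. Since $Q(0)=Q(1)=1$, we can lift $Q$ to a monic integer polynomial
$P_0=1+x(x-1)h(x)$. Put
\[ P=P_0+2\nu\, x^2(x-1)^2(x^2+1)^{m-3},\qquad \nu\in\Z,\ \nu>0. \]
The polynomial $P_0$ is positive near $0$, $1$ and $\pm\infty$. The added term
is non-negative, and it is positive on the remaining compact part of $\R$.
Hence $P>0$ on $\R$ for large $\nu$. \qed

\medskip

Fix $P$ as in Lemma \ref{poly}. It is irreducible. Indeed, a monic integer
factor has no real roots, so it has even degree and constant term 1, and a
proper factor would give $d_k=0$. Thus $A$ is diagonalizable over $\C$ and
has no real eigenvalues. Since $d_2\neq 0$, it has no eigenvalues on the
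unit circle.

Choose one eigenvalue $\alpha_j$ from each conjugate pair. This gives an
identification $\R^{2m}=\C^m$ in which
$A=\operatorname{diag}(\alpha_1,\dots,\alpha_m)$. So $A$ is an automorphism of
the complex torus $T=\C^m/\Z^{2m}$, linear at $0$.

\begin{corollary}\label{tori}
The holomorphic open book $M_A$ of $(T,A,0)$ is diffeomorphic to
$S^1\times N$, where $N$ is a simply connected $\Z/2$-homology sphere.
For $m=2$, $N$ is diffeomorphic to $S^5$. For $m=3$, it is homeomorphic
to $S^7$.
\end{corollary}

\noindent{\bf Proof:} We have $H_k(T,\Z)=\Lambda^k\Z^{2m}$ and $d_1=1$, so
Proposition \ref{topology} applies. For $m=2,3$ it shows that $N$ is a
homotopy sphere. A smooth homotopy sphere of dimension $\geq 5$ is
homeomorphic to the standard one, and in dimension 5 it is diffeomorphic
to it (\cite{Sm}, \cite{KM}). \qed

\begin{remark}\label{entropy}
The flow $\Phi_s$ descends to $M_A$, and $\Phi_{2\pi i}$ acts on each page
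$T\backslash 0$ by $A$. The Haar measure on a page is therefore an invariant
probability measure on $M_A$. Its entropy is
$\eta=\sum\log|\alpha|>0$, the sum taken over the roots of $P$ with
$|\alpha|>1$. By the variational principle, $\Phi_{2\pi i}$ has topological
entropy at least $\eta$.
\end{remark}

\subsection{K3 surfaces}\label{K3}

We use the following result of McMullen.

\begin{theorem}\label{mcm} (\cite{McM})
There is a K3 surface $Y$ with $\Pic(Y)=0$ and an automorphism $f$ of $Y$
with the following properties. It has a fixed point $o$ near which it is
holomorphically conjugate to a diagonal rotation of $\C^2$. Its
characteristic polynomial on $H^2(Y,\Z)$ is a Salem polynomial $P$ of degree
22 with $|P(1)|=1$. \qed
\end{theorem}

By Proposition \ref{topology} and \cite{Sm}, \cite{KM}, the holomorphic open
book $M_{K3}$ of $(Y,f,o)$ is diffeomorphic to $S^1\times S^5$.

\begin{remark}
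A complex structure on $S^6$, with $f=\Id$, also satisfies the hypotheses of
Proposition \ref{topology}, and leads to $S^1\times S^7$. Our examples do not
depend on such a structure. There is no similar shortcut for $S^1\times S^5$,
since $S^4$ is not almost complex.
\end{remark}

\section{Comparison with manifolds of Hopf type}\label{comparison}

In this section $M$ is any holomorphic open book with $\pi_1(N)=1$.
Thus $\tilde M$ is the universal cover of $M$.

\subsection{LCK metrics and pseudoconvex hypersurfaces}

\begin{proposition}\label{lck}
$M$ has no LCK metric.
\end{proposition}

\noindent{\bf Proof:} An LCK metric gives a K\"ahler form $\omega$ on
$\tilde M$ with $\gamma^*\omega=\kappa\omega$, $\kappa>0$. We have
$\kappa\neq 1$, because $b_1(M)=1$.

Suppose that $\kappa>1$. By \eqref{opposite}, there is $a>0$ such that
$|t|^{2a}\omega^{n-1}$ is $\gamma$-invariant, and so descends to $M$. Then
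\[ i\6\bar\6\big(|t|^{2a}\omega^{n-1}\big)
   =i\6\bar\6|t|^{2a}\wedge\omega^{n-1} \]
is an exact current on $M$. It is also a non-zero positive measure, which is
impossible. If $\kappa<1$, the same argument applies to
$|w_1|^{2a}\omega^{m-1}$ on $H$, since $m\geq 2$. \qed

\medskip

A {\bf global strongly pseudoconvex hypersurface} is a compact connected
strongly pseudoconvex real hypersurface with connected complement
(see \cite{Ka2}). We use a standard maximum principle.

\begin{lemma}\label{max}
Let $X$ be a connected complex manifold of dimension $\geq 2$. Let
$D\subset X$ be a closed set which, near each boundary point, has the form
$\{\psi\geq 0\}$ with $\psi$ smooth and strictly plurisubharmonic. If $h$ is
holomorphic on $X$ and $|h|$ restricted to $D$ attains its maximum, then $h$
is constant.
\end{lemma}

\noindent{\bf Proof:} It suffices to find a maximum in the interior of $D$.
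Let $x$ be a maximum on the boundary. The zero set of the Levi polynomial of
$\psi$ at $x$ contains a germ of a curve through $x$, and $\psi>0$ on this
curve away from $x$. The function $|h|$ is constant on the curve. \qed

\begin{proposition}\label{gsph}
$M$ has no global strongly pseudoconvex hypersurface.
\end{proposition}

\noindent{\bf Proof:} Such a hypersurface is co-oriented by its Levi form, and
some loop crosses it exactly once. So it is dual to a generator of
$H^1(M,\Z)$, and lifts to a compact hypersurface separating the two ends of
$\tilde M=\R\times N$. Let $D$ be the closed pseudoconcave side of this lift.

Suppose that $D$ contains the end $\ell\to+\infty$. The function $|t|e^\ell$
is $\R$-invariant, hence bounded. So $t\to 0$ at this end, and $|t|$ attains
its maximum on $D$. This contradicts Lemma \ref{max}.

Suppose that $D$ contains the end $\ell\to-\infty$. On $\tilde H$ we have
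$\ell=\ell_2$, so there this end is $w\to 0$. Hence $|w_1|$ attains its
maximum on $D\cap\tilde H$. This contradicts Lemma \ref{max} for
$X=\tilde H$. \qed

\subsection{Gauduchon metrics and small deformations}

The functions $t$ and $w_1$ need not survive a deformation. We replace them
by an open condition.

\begin{definition}
Let $X$ be a compact connected complex manifold of dimension $d\geq 2$, and
$\tilde X$ a connected infinite cyclic cover with deck generator $\delta$.
A non-zero holomorphic function $h$ on $\tilde X$ is {\bf automorphic with
factor $\lambda$} if $h\circ\delta=\lambda h$. We call $\delta$
{\bf positive} if there are a Hermitian form $\omega$ on $X$ and a smooth
real function $\phi$ on $\tilde X$ such that
\[ \phi\circ\delta=\phi-1,\qquad i\6\bar\6\phi\wedge\omega^{d-1}>0. \]
\end{definition}

Automorphic functions with factor $\lambda$ are the non-zero sections of a
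flat line bundle $L_\lambda$ on $X$. Positivity persists under small
deformations of $X$, because $d\phi$ descends to the compact manifold $X$
and the inequality is strict.

\begin{lemma}\label{sign}
\ \begin{description}
\item[(i)] If some automorphic function with factor $|\lambda|<1$ has a zero,
then $\delta$ is positive.
\item[(ii)] If $\delta$ is positive, there are no automorphic functions with
factor $|\lambda|>1$.
\end{description}
\end{lemma}

\noindent{\bf Proof:} (i) Choose a Gauduchon form $\omega$, so that
$\6\bar\6\omega^{d-1}=0$ (\cite{Ga}). Choose a smooth $\phi_0$ with
$\phi_0\circ\delta=\phi_0-1$. If $h$ is the given function, then
$\log|h|+\phi_0\log|\lambda|$ descends to $X$. The Poincar\'e--Lelong formula
gives
\[ -\log|\lambda|\int_X i\6\bar\6\phi_0\wedge\omega^{d-1}
   =\pi\int_{\operatorname{div}h}\omega^{d-1}>0, \]
where $\operatorname{div}h$ is regarded as a divisor on $X$. The elliptic
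operator $v\mapsto i\6\bar\6v\wedge\omega^{d-1}$ has index 0, and its kernel
consists of the constants. So its image consists of all top forms with
integral 0. We can therefore choose $v$ on $X$ such that
$i\6\bar\6(\phi_0+v)\wedge\omega^{d-1}$ is a positive multiple of $\omega^d$.

(ii) Let $h$ be such a function. Then $\log|h|+\phi\log|\lambda|$ descends to
$X$, and attains its maximum at a point where $h\neq0$. At this point its
complex Hessian has positive trace, a contradiction. \qed

\begin{lemma}\label{stable}
The normal bundle of $H$ in $M$ has vanishing $H^1$.
\end{lemma}

\noindent{\bf Proof:} By \eqref{opposite}, the normal bundle is $L_{1/e}$,
taken with respect to $\gamma$. The cyclic cover $\tilde H\to H$ gives an
exact sequence
\[ H^0(\tilde H,\calo)\xrightarrow{\gamma^*-1/e}H^0(\tilde H,\calo)\to
   H^1(H,L_{1/e})\to H^1(\tilde H,\calo)
   \xrightarrow{\gamma^*-1/e}H^1(\tilde H,\calo). \]
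The operator $\gamma^*$ multiplies a monomial $w^a$ by
$e^{\langle\mu,a\rangle}$. The space $H^0(\tilde H,\calo)$ consists of entire
power series, and $|e^{\langle\mu,a\rangle}-1/e|\geq 1-1/e$ when all
$a_j\geq0$. So the first arrow is surjective.

For $m\geq3$, we have $H^1(\tilde H,\calo)=0$. For $m=2$, this group consists
of the Laurent series on $(\C^*)^2$ involving only $a_1,a_2\leq-1$. For these
exponents $|e^{\langle\mu,a\rangle}|<e^{-2}$, so the last arrow is
injective. \qed

\begin{proposition}\label{small}
Let $M_b$ be a holomorphic family of compact manifolds over a disc, with
$M_0=M$. For $b$ close to 0, there is no holomorphic map
$G:\tilde M_b\to\C^k\backslash0$ such that
\begin{equation}\label{cone}
G\circ\delta=gG,\quad \delta\in\{\gamma,\gamma^{-1}\},\quad
g\text{ a linear contraction.}
\end{equation}
Equivalently, every holomorphic map from $M_b$ to a linear Hopf manifold
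is constant.
\end{proposition}

\noindent{\bf Proof:} A map to $(\C^k\backslash0)/\langle g_0\rangle$ lifts to
a map $G$ with $G\circ\gamma=g_0^jG$. It is constant exactly when $j=0$. This
gives the equivalence.

By \eqref{opposite} and Lemma \ref{sign} (i), $\gamma$ is positive for $M$,
and $\gamma^{-1}$ is positive for $H$. Kodaira's stability theorem
(\cite{Ko1}) says that a compact submanifold whose normal bundle has $H^1=0$
extends to a family of submanifolds of the nearby fibres. By Lemma
\ref{stable}, we obtain deformations $H_b\subset M_b$ of $H$. For small $b$,
$\gamma$ is still positive for $M_b$, and $\gamma^{-1}$ is still positive
for $H_b$.

Suppose that $G$ exists. Put $X=H_b$ if $\delta=\gamma$, and $X=M_b$
otherwise. In both cases $\delta^{-1}$ is positive for $X$. The linear span of
$G(\tilde X)$ is non-zero and $g$-invariant. Compose $G$ with a linear form on
this span which is an eigenvector of $g$. The result is a non-zero function on
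$\tilde X$, automorphic for $\delta^{-1}$ with factor of modulus $>1$. This
contradicts Lemma \ref{sign} (ii). \qed

\subsection{Arbitrary deformations}

We use two results of Ornea and Verbitsky (\cite{OV1}; see also
\cite[\S1.1]{OV2}). In dimension $\geq3$, being of Hopf type is equivalent to
having an LCK metric with potential, and the latter property is stable under
small deformations.

\begin{theorem}\label{large}
No deformation of $M$ is of Hopf type.
\end{theorem}

\noindent{\bf Proof:} Assume the contrary. Join the two points of the base by
a real analytic path and complexify it. We obtain a family $M_b$ over a disc
$\Delta$, with $M_0=M$, whose fibres over a non-empty open set are of Hopf
type. These fibres admit maps $G$ as in \eqref{cone}. We shall continue such
maps to fibres arbitrarily close to $M_0$, contradicting
Proposition \ref{small}.

\smallskip

{\bf Step 1.} Fix $\delta\in\{\gamma,\gamma^{-1}\}$ which occurs in
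\eqref{cone} for uncountably many $b$. Let
\[ Z_p=\{(b,\lambda_1,\dots,\lambda_p)\in\Delta\times(\C^*)^p\ |\
   H^0(M_b,L_{\lambda_j})\neq0\text{ for all }j\}. \]
By Grauert's semicontinuity theorem, $Z_p$ is a closed analytic set. An
automorphic function with $|\lambda|=1$ is constant by the maximum principle.
So on $Z_p$, the only value of modulus 1 that $\lambda_j$ can take is 1.
It follows that the fibres of $Z_1\to\Delta$, and hence of $Z_p\to\Delta$,
are discrete. In particular $\dim Z_p\leq 1$.

Given $G$ and $g$, write $g=\bigoplus_{j=1}^p\lambda_jJ_j$, where the $J_j$
are unipotent Jordan blocks. Discard the blocks in which the component of $G$
is zero. Each remaining block gives an automorphic function with factor
$\lambda_j$, so $(b,\lambda)\in Z_p$.

There are only countably many choices of $p$, of the block sizes, and of an
irreducible component of $Z_p$. We may therefore fix the block sizes and an
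irreducible curve $Z\subset Z_p$, closed in $\Delta\times(\C^*)^p$, which
contains uncountably many points obtained in this way. Let $\hat Z$ be its
normalization. The function $\lambda_j$ on $\hat Z$ is constant or open,
takes a value in the unit disc, and omits all points of the unit circle
other than 1. Hence
\begin{equation}\label{inside}
|\lambda_j|<1\quad\text{everywhere on }Z.
\end{equation}

{\bf Step 2.} We claim that a map $G$ exists at every point of $\hat Z$
outside a discrete set. Pull the family back to $\hat Z$, and consider on its
total space the holomorphic bundle $V$ with factor of automorphy
$\bigoplus\lambda_jJ_j$. A map $G$ is a nowhere vanishing section of $V$ on a
fibre. The direct image of $V$ is coherent, and commutes with base change
outside a discrete set. Choose a point outside this set at which $G$ exists.
The Riemann surface $\hat Z$ is non-compact, hence Stein. So $G$ extends to a
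section of $V$ over the whole family. The zero set of this section projects
to a proper analytic subset of $\hat Z$, which proves the claim.

\smallskip

{\bf Step 3.} We claim that the image of $Z$ is dense in $\Delta$. Put
\[ v(b)=\sup\Big\{\sum_j\log|\lambda_j|\ \Big|\ (b,\lambda)\in Z\Big\}, \]
with $v(b)=-\infty$ if the fibre is empty. By \eqref{inside}, the points of
$Z$ with $\sum\log|\lambda_j|\geq-K$ satisfy $e^{-K}\leq|\lambda_j|\leq1$.
As $Z$ is closed in $\Delta\times(\C^*)^p$, they form a set which is proper
over $\Delta$. Therefore $v$ is upper semicontinuous, and the supremum is
attained when it is finite.

Near a point where the supremum $v(b)$ is attained, $\hat Z$ is a finite
branched cover of a disc around $b$. The maximum of $\sum\log|\lambda_j|$ over
its sheets is subharmonic, is at most $v$, and equals $v$ at $b$. So $v$
satisfies the mean value inequality at $b$. Thus $v$ is subharmonic on
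$\Delta$. It is not identically $-\infty$, hence it is finite on a dense set.
This proves the claim.

\smallskip

By Step 3, the preimage in $\hat Z$ of any neighbourhood of $0\in\Delta$ is a
non-empty open set. By Step 2 and \eqref{inside}, it contains a point at which
\eqref{cone} has a nowhere vanishing solution. This contradicts
Proposition \ref{small}. \qed

\section{Holomorphic bundles on open books}\label{bundles}

\subsection{Divisors}

In this subsection $M$ is $M_A$ or $M_{K3}$. In both cases $Y$ is K\"ahler and
$H^2(M,\Q)=0$.

\begin{claim}\label{nozero}
Let $L$ be a holomorphic line bundle on $Y\backslash o$ with $c_1(L)=0$ in
rational cohomology. Then a non-zero section of $L$ has no zeros.
\end{claim}

\noindent{\bf Proof:} The divisor of the section extends to $Y$ by the
Remmert--Stein theorem. Its class vanishes, because
$H^2(Y,\Q)=H^2(Y\backslash o,\Q)$. Since $Y$ is K\"ahler, the divisor is
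empty. \qed

\begin{proposition}\label{divisors}
The binding $H$ is the only irreducible hypersurface in $M$. In particular,
all meromorphic functions on $M$ are constant.
\end{proposition}

\noindent{\bf Proof:} Any other hypersurface $D$ meets the image of some page
$\{t=t_0\}$. Claim \ref{nozero}, applied to $\calo(D)$, shows that $D$
contains this image. So the preimage of $D$ in $\tilde M$ contains all the
pages $\{t=e^{-j}t_0\}$, $j\in\Z$. They accumulate on $\tilde H$. A local
equation of $D$ near a point of $H$ then vanishes identically, which is
absurd. A non-constant meromorphic function would give infinitely many
hypersurfaces. \qed

\subsection{Irreducible bundles from periodic orbits}

\begin{theorem}\label{irred}
For every sufficiently large $r$, the manifold $M_A$ carries an irreducible
holomorphic bundle of rank $r$.
\end{theorem}

\noindent{\bf Proof. Step 1.} Let $\Gamma=\Z^{2m}$ be the lattice of $T$.
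The number of unitary characters of $\Gamma$ fixed by $A^r$ is
$|\det(A^r-1)|$. Since $A$ has no eigenvalues on the unit circle, this is
asymptotic to $e^{\eta r}$, with $\eta>0$ as in Remark \ref{entropy}. The
characters of smaller period contribute $O(re^{\eta r/2})$. So for all large
$r$ there is a character $\chi$ of period exactly $r$.

The group $\pi_1(S)=(\Gamma\rtimes\langle\sigma\rangle)\times\langle\gamma\rangle$
acts on $\C^r$, with basis $e_j$, $j\in\Z/r$, by
\[ x\cdot e_j=\chi(A^{-j}x)e_j\ \ (x\in\Gamma),\qquad
   \sigma\cdot e_j=e_{j+1},\qquad \gamma\cdot e_j=e_j. \]
Let $B_0$ be the associated flat bundle on $S$. Its pullback to $\C\times T$
is $\bigoplus_jE_j$, where the $E_j$ are pairwise non-isomorphic unitary flat
line bundles on $T$. The map $\sigma$ permutes the summands cyclically.

\smallskip

{\bf Step 2.} We transplant $B_0$ to $M_A$. Choose a matrix $K$ such that
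$e^{2\pi iK}$ is the action of $\sigma$ on $\C^r$. Sections of $B_0$ over open
subsets of $U/\langle\gamma\rangle$ are $\C^r$-valued functions $g(u,z)$ with
$g\circ\sigma=e^{2\pi iK}g$ and $g\circ\gamma=g$. The function $g'=e^{-uK}g$
is $\sigma$-invariant. So these sections are the same as functions $g'(t,w)$
satisfying
\[ g'\circ\gamma=e^Kg'. \]
This rule also defines a bundle on $W/\langle\gamma\rangle$. Gluing it to
$B_0|_{S\backslash C}$, we obtain a holomorphic bundle $B$ on $M_A$.

\smallskip

{\bf Step 3.} Suppose that $F\subset B$ is a coherent subsheaf of rank $k$,
$0<k<r$. Let $L\subset\Lambda^kB$ be the saturation of the image of
$\Lambda^kF$. It is a line bundle, the map $L\to\Lambda^kB$ vanishes only in
codimension $\geq2$, and its values are decomposable $k$-vectors. On
$\C\times(T\backslash0)$ this map has components
\[ s_I:\ L\to\bigotimes_{j\in I}E_j,\qquad I\subset\Z/r,\ |I|=k. \]
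For $u\in\C$, let ${\cal I}(u)$ be the set of those $I$ for which $s_I$ is not
identically zero on $\{u\}\times(T\backslash0)$. This set is non-empty, since
a page has codimension 1. As $H^2(M_A,\Q)=0$, Claim \ref{nozero} shows that
$s_I$ has no zeros on this page when $I\in{\cal I}(u)$.

Suppose that ${\cal I}(u)$ has more than one element. The non-zero Pl\"ucker
coordinates of a decomposable $k$-vector satisfy the basis exchange property.
Hence there are $I,J\in{\cal I}(u)$ with $J=(I\backslash\{j\})\cup\{j'\}$,
$j\neq j'$. Then $s_J/s_I$ is a non-zero section of $E_{j'}\otimes E_j^{-1}$
over $T\backslash0$, and it extends to $T$ by Hartogs' theorem. But a
non-trivial unitary flat line bundle on $T$ has no non-zero sections.

So ${\cal I}(u)$ consists of a single set $I(u)$. Non-vanishing is an open
condition, hence $I(u)$ is locally constant, and therefore constant on $\C$.
On the other hand, $\sigma$-equivariance gives $I(u+2\pi i)=I(u)+1$.
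A proper non-empty subset of $\Z/r$ cannot be invariant under this shift.
This contradiction proves that $B$ is irreducible. \qed

\begin{remark}
An irreducible bundle is stable for every Gauduchon metric. So $M_A$ has
stable non-filtrable bundles of all large ranks, while on a diagonal Hopf
manifold of the same dimension all stable bundles are filtrable (\cite{V}).
\end{remark}

\subsection{A non-filtrable tangent bundle}\label{tangent}

We prove Theorem \ref{mainK3} for $M=M_{K3}$. This manifold is diffeomorphic
to $S^1\times S^5$ (Subsection \ref{K3}), and Section \ref{comparison} applies
to it. It remains to show that $TM$ is not filtrable.

The form $dt$ defines a surjection $TM\to L_{1/e}$. Its kernel has rank 2, and
restricts to the tangent bundle on each page. If $TM$ were filtrable, we could
intersect the filtration with this kernel and obtain a subsheaf of rank 1.
Its restriction to a general page is a meromorphic line field on
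$Y\backslash o$. By Levi's extension theorem, the line field extends across
$o$, and gives a non-zero map from a line bundle on $Y$ to $TY$. Since
$\Pic(Y)=0$, this is a non-zero holomorphic vector field. A K3 surface has no
such fields. This proves Theorem \ref{mainK3}. \qed

\end{document}
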